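\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\D}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Self-excited oscillations of exterior flows]{Self-excited oscillations of two-dimensional exterior Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a planar exterior domain in which the Navier-Stokes equations, with no external force, the non-slip boundary condition and a constant velocity at infinity, have a non-stationary time-periodic solution. The obstacle is a finite union of disks. As an application, global solutions for asymptotically constant initial data need not approach stationary solutions.
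\end{abstract}

\maketitle

\section{Introduction}

We study a viscous fluid streaming past a fixed obstacle in the plane. In the exterior $\Omega$ of the obstacle, the velocity and the pressure satisfy
\begin{equation*}
\begin{aligned}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \D u&=0 &&\text{in } \Omega,\\
u&=0 &&\text{on } \partial\Omega,\\
u&\to u_\infty &&\text{as } |x|\to\infty .
\end{aligned}
\tag{1.1}
\end{equation*}
Let $BUC_\sigma$ denote the space of bounded uniformly continuous solenoidal fields vanishing on $\partial\Omega$, and $\dot H^1_0$ the space of fields with a finite Dirichlet integral vanishing on $\partial\Omega$. Abe \cite{Ab} proved that (1.1) has a unique global mild solution for every $u_0\in BUC_\sigma\cap\dot H^1_0$ tending to $u_\infty$, whatever the Reynolds number $|u_\infty|\operatorname{diam}\Omega^c$. He asked whether these solutions approach stationary solutions as $t\to\infty$.

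For small Reynolds numbers, a stationary solution was constructed by Finn and Smith \cite{FS}. It is unique among solutions with a finite Dirichlet integral \cite{KR}, and stable under small localized perturbations \cite{Ma}; see \cite{Wa} for a recent result in the whole plane. For larger Reynolds numbers, experiments show that the fluid starts to oscillate, although no datum in (1.1) depends on time. The onset of oscillations has been studied by Babenko \cite{Ba}, Sazonov \cite{Sa} and Melcher, Schneider and Uecker \cite{MSU} in three dimensions, and by Galdi \cite{Ga16} for (1.1). These bifurcation theorems assume that a pair of eigenvalues of the linearized operator crosses the imaginary axis. To our knowledge, this assumption has not been verified for any obstacle, and no non-stationary periodic solution of (1.1) was known. Existing examples of spontaneous oscillations, such as the computer-assisted ones in \cite{AK}, \cite{BBLV}, concern forced flows in bounded or periodic domains.

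The purpose of this paper is to show, without any spectral assumption, that a uniform stream past a fixed obstacle can sustain an oscillation.

\begin{thm}
For every $u_\infty\in\R^2\setminus\{0\}$, there exists an exterior domain $\Omega$, the complement of finitely many disjoint closed disks, such that (1.1) has a smooth solution $u$ in $\overline\Omega\times\R$ which is periodic in time and not stationary. It satisfies $u\in C(\R;BUC_\sigma)$, $\nabla u\in C(\R;L^2)$ and $u\to u_\infty$ uniformly in $t$. The total area of the disks can be taken arbitrarily small.
\end{thm}

This gives a negative answer to the question in \cite{Ab}.

\begin{cor}
For the domain of Theorem 1.1, there exists $u_0\in BUC_\sigma\cap\dot H^1_0$ tending to $u_\infty$ whose mild solution has no limit as $t\to\infty$, even in the sense of distributions.
\end{cor}

\begin{rems}
(i) The number of disks and the Reynolds number are large, and we give no explicit values. The theorem does not cover a single circular cylinder.

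\noindent
(ii) Our solution is symmetric about an axis parallel to $u_\infty$, so it is not a von K\'arm\'an street. We do not discuss its stability.
\end{rems}

Let us describe the proof. A cloud of small disks acts on the fluid as a resistance $\mu(x)u$ with $\mu\geq0$ (the Brinkman law \cite{CM}, \cite{Al}). A basic obstacle to the study of (1.1) is that stationary solutions are in general not known to exist at large Reynolds numbers. We avoid it by prescribing a symmetric stationary flow and solving for $\mu$. This is an ordinary differential equation, and the only constraint is the sign of $\mu$.

The first step is to find an instability. We let $\mu$ contain two gratings of strength $\e$ and period of order $\e^2$, one behind the other, shifted by a quarter of a period. A cross flow displaces the striped flow in the first grating. The stream carries the displaced stripes to the second grating, where they change the total drag. This change creates a potential flow, which is felt upstream as a cross flow. The gain of this loop remains of order one as $\e\to0$, and the limit eigenvalue equation is approximately
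\begin{equation*}
1=\kappa e^{-i\omega L},
\end{equation*}
where $\omega$ is the frequency, $L$ the distance between the gratings and $\kappa$ the strength of the second one. Resonances with higher harmonics are excluded by analytic continuation in $\e$. The mechanism combines two ideas from physics: the feedback loop of an edge tone \cite{Po}, and the large-scale force produced by a small-scale flow in the anisotropic kinetic alpha effect \cite{FSS}.

To keep $\mu$ positive, the gratings are placed in a weak screen. The second step is to give this screen a finite drag, by embedding it in a much wider flow with an explicit wake.

In the last step we replace $\mu$ by disks and find a periodic solution by a degree argument, in the spirit of the topological approach to the Hopf bifurcation \cite{Iz}. As in \cite{Ga16}, the time average and the oscillating part are estimated separately. We do not know whether the stationary flow is non-degenerate, and compensate for this by treating the radii of the disks as unknowns.

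Section 2 introduces the Brinkman system. Section 3 constructs the instability, and Section 4 embeds it in a flow with a decaying resistance. Section 5 treats the approximation by disks. Theorem 1.1 and Corollary 1.2 are proved in Section 6.

\section{The Brinkman system}

In this section, we fix the notation for the system
\begin{equation*}
\partial_t u-\nu\Delta u+u\cdot\nabla u+\mu u+\nabla p=0,\qquad \D u=0\qquad\text{in }\R^2. \tag{2.1}
\end{equation*}
The viscosity $\nu$ will be removed by scaling at the end. A field $u=(u_1,u_2)$ is \emph{symmetric} if $u_1$ is even and $u_2$ is odd in $x_2$. Parities always refer to $x_2$. The coefficient $\mu$ is even, and velocities are symmetric unless otherwise stated. We write $\nabla^\perp=(\partial_2,-\partial_1)$ and $\|\cdot\|_q$ for the $L^q$-norm. The Helmholtz projection in $\R^2$ is denoted by $\p$. We fix an even function $\chi_0\in C_c^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$.

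Taking the rotation, we see that $U=\nabla^\perp\Psi$ is a stationary solution of (2.1) if and only if
\begin{equation*}
\D(\mu\nabla\Psi)=-G[\Psi],\qquad G[\Psi]=\nabla^\perp\Psi\cdot\nabla\Delta\Psi-\nu\Delta^2\Psi. \tag{2.2}
\end{equation*}

\begin{prop}
Let $\Psi\in C^3$ be odd, with $\nabla\Psi$ bounded and $\inf\partial_2\Psi>0$. Let $g$ be odd and continuous, and let $\sup_{x_1}(|g|+|\Delta\Psi|)$ be integrable in $x_2$. Set
\begin{equation*}
m[\Psi,g](x)=\int_{x_2}^\infty\frac{g}{\partial_2\Psi}\exp\Big(\int_{x_2}^{r}\frac{\Delta\Psi}{\partial_2\Psi}\dd r'\Big)\dd r, \tag{2.3}
\end{equation*}
where the integrals are taken along the gradient line of $\Psi$ through $x$, parametrized by its second coordinate. Then $m=m[\Psi,g]$ is an even, bounded and continuous solution of $\D(m\nabla\Psi)=-g$. It is positive if $g>0$ for $x_2>0$, and compactly supported if $g$ is. Every compactly supported $C^1$-solution is given by (2.3).
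\end{prop}

\begin{proof}
The gradient lines are even graphs over the $x_2$-axis with bounded slope. Along them the equation reads $\partial_2\Psi\,\mathrm{d}m/\mathrm{d}x_2+m\Delta\Psi=-g$. This gives (2.3) for $g\in C^1_c$, and the general case follows by dominated convergence. The inner integrand is odd, so $m$ is even. The other assertions are read off from (2.3) for $x_2\ge0$.
\end{proof}

The linearized operator at $(U,\mu)$ is
\begin{equation*}
\cA v=\p(-\nu\Delta v+U\cdot\nabla v+v\cdot\nabla U+\mu v).
\end{equation*}
It is defined on the space $H^2_\sigma$ of complex, symmetric, solenoidal $H^2$-fields.

\begin{prop}
For $\nu,\omega_0,M>0$ there exist $c,C>0$ with the following property. If $|U|\le M$, $|\nabla U|\le c$, $\mu\ge0$ is bounded and $\omega\ge\omega_0$, then
\begin{equation*}
\|\nabla v\|_2^2+\omega\|v\|_2^2\le C\,|((i\omega+\cA)v,v)|. \tag{2.4}
\end{equation*}
\end{prop}

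\begin{proof}
Let $I=|((i\omega+\cA)v,v)|$. The real and imaginary parts give
\begin{equation*}
\nu\|\nabla v\|_2^2\le I+c\|v\|_2^2,\qquad \omega\|v\|_2^2\le I+M\|v\|_2\|\nabla v\|_2+c\|v\|_2^2 .
\end{equation*}
We apply Young's inequality and take $c$ small.
\end{proof}

In this case $i\omega+\cA$ is invertible by the Lax--Milgram theorem. It remains Fredholm of index zero if the coefficients are changed on a bounded set.

We express the crossing of an eigenvalue in a form which is stable under perturbations. Let $\cA_\kappa$ be a family of linearized operators, $D\subset\R\times(0,\infty)$ a closed disk and $Q$ a rectangle. Let $f\in L^2(Q)$ be a symmetric field and $\ell$ a bounded functional on $L^2(Q)$, both continuous in $(\kappa,\omega)\in D$. We consider the following conditions.

\smallskip
\noindent
(C1) The operator $ik\omega+\cA_\kappa$ is injective for all $(\kappa,\omega)\in D$ and all integers $k\ge2$.

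\noindent
(C2) For all $(\kappa,\omega)\in D$, there is exactly one $v\in H^2_\sigma$ such that
\begin{equation*}
(i\omega+\cA_\kappa)v+\ell(v)\p f=\p f. \tag{2.5}
\end{equation*}

\noindent
(C3) The function $d(\kappa,\omega)=1-\ell(v)$ has no zero on $\partial D$, and its winding number along $\partial D$ is not zero.

\section{An instability created by two gratings}

The goal of this section is the following result, in which the resistance is independent of $x_2$ outside a rectangle.

\begin{thm}
For every $\e_0>0$, there exist $\nu\in(0,\e_0)$, a rectangle $Q$ and a non-negative $\mu_0\in C_c^\infty(\R)$ with
\begin{equation*}
|\mu_0(t)|+|\mu_0'(t)|+|\mu_0''(t)|\le\e_0e^{-|t|}, \tag{3.1}
\end{equation*}
and a family of solutions $(x_2+\phi_\kappa,\mu_\kappa)$ of (2.2), continuous in $\kappa$, with the following properties. The functions $\phi_\kappa\in C^9$ and $\mu_\kappa-\mu_0(x_1)$ are supported in a fixed rectangle in the interior of $Q$. We have $|\partial_2\phi_\kappa|\le1/2$, and $\mu_\kappa>0$ on $Q$. The conditions (C1)--(C3) hold for some $D$, $f$ and $\ell$.
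\end{thm}

\subsection{The stationary flows}

We set
\begin{equation*}
\chi(t)=(1-t^2)_+^{10},\qquad \alpha(t)=\chi(t/t_0),\qquad \tilde\alpha(z)=\int e^{zt}\alpha(t)\dd t.
\end{equation*}
The Fourier transform of $\chi$ is real, decreases strictly just to the right of the origin and vanishes at infinity. Its modulus is maximal only at the origin. Hence we can fix $t_0\in(0,1)$ and then $\varrho\in(0,1/2)$ so small that
\begin{equation*}
(1+\varrho)\sup_{\omega\ge3/2}\frac{\tilde\alpha(i\omega)^2}{\tilde\alpha(i)^2}<1. \tag{3.2}
\end{equation*}
Let $L\in2\pi\mathbb N$ be a large number, to be fixed in Subsection 3.2. We set $Q=[-2,L+2]\times[-2,2]$ and
\begin{equation*}
a=\alpha(x_1)\chi(x_2),\qquad b=\beta\,\alpha(x_1-L)\,x_2\chi(x_2),\qquad \beta=\frac{2\pi L^3}{\tilde\alpha(i)^2\int t^2\chi^2\dd t}.
\end{equation*}
We take a non-negative $m_0\in C_c^\infty(\R)$ which on $[-2,L+2]$ equals a constant larger than $1+\|\partial_1a\|_\infty+2\|\partial_1b\|_\infty$. For small $\e>0$ and $|\kappa-1|\le1/2$, we define
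\begin{equation*}
\nu=\e^5,\qquad y=x_2/\e^2,\qquad \phi=\e^3(a\sin y+\kappa b\cos y),\qquad \mu_0=\e m_0(x_1),
\end{equation*}
and
\begin{equation*}
\Psi=x_2+\phi,\qquad \mu=\mu_0+m\big[\Psi,G[\Psi]+\D(\mu_0\nabla\Psi)\big].
\end{equation*}
Then $(\Psi,\mu)$ solves (2.2). The velocity $U=e_1+V$ satisfies
\begin{equation*}
\begin{gathered}
V_1=\e(a\cos y-\kappa b\sin y)+O(\e^3),\qquad V_2=O(\e^3),\\
\partial_2V_1=-\e^{-1}(a\sin y+\kappa b\cos y)+O(\e).
\end{gathered}
\tag{3.3}
\end{equation*}
These expansions may be differentiated in $x_1$ and $\kappa$.

\begin{prop}
The function $\mu-\mu_0$ is supported in the two rectangles which support $a$ and $b$, and
\begin{equation*}
\mu=\mu_0-\partial_1V_1+O(\e^2),\qquad \partial_\kappa\mu,\ \partial_\kappa^2\mu=O(\e). \tag{3.4}
\end{equation*}
In particular, $\mu>0$ on $Q$. The map $(\e,\kappa)\mapsto\mu\in L^\infty$ is real analytic.
\end{prop}

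\begin{proof}
The vertical sides of the two rectangles are gradient lines of $\Psi$, so (2.3) gives the support. On each closed rectangle, $\Psi$ agrees with a function which is analytic in $(x,\e,\kappa)$, and $\mu_0$ is constant. Analytic dependence of solutions of ordinary differential equations gives the last assertion.

We define $\mu^*$ by $\mu^*U_1=\mu_0-U\cdot\nabla U_1+\nu\Delta U_1$. By (3.3), $\mu^*$ satisfies (3.4), and
\begin{equation*}
\mu^*U+U\cdot\nabla U-\nu\Delta U=\mu_0e_1+re_2,\qquad r=\mu^*V_2+U\cdot\nabla V_2-\nu\Delta V_2 .
\end{equation*}
Hence $n=(\mu-\mu^*)\partial_2\Psi$ vanishes for $|x_2|\ge1$ and solves
\begin{equation*}
\partial_2n+\partial_1(\sigma n)=\partial_1r,\qquad \sigma=\partial_1\Psi/\partial_2\Psi.
\end{equation*}
The functions $\sigma$ and $r$, with their derivatives in $(x_1,\kappa)$ up to order three, are $O(\e^3)$. By integration along the characteristics, $n$ and its derivatives in $(x_1,\kappa)$ up to order two are $O(\e^3)$.
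\end{proof}

\subsection{The limit problem}

Let $s=i\omega$ with $\omega>0$. We set
\begin{equation*}
Tg=\int_{-\infty}^{x_1}e^{-s(x_1-t)}g(t,x_2)\dd t,\qquad \cR_0=T\p .
\end{equation*}
The composition is defined after the Fourier transform in $x_2$, which turns $\p$ into a convolution in $x_1$ with a finite measure. For a field $v$ and an odd function $z(x_2)$, we set
\begin{equation*}
Z[v]=\int e^{sx_1}\alpha(x_1)v_2\dd x_1,\qquad F[z]=\kappa\big(\tfrac12\partial_1b-sb\big)e^{-sx_1}\chi(x_2)z\,e_1 .
\end{equation*}
The feedback loop is the operator $Kz=Z[\cR_0F[z]]$ on the odd functions in $L^2(\chi^2\mathrm{d}x_2)$. Let $\Pi z=\langle z\rangle x_2$ be the orthogonal projection onto the function $x_2$. We choose
\begin{equation*}
f=F[x_2],\qquad \ell(v)=\langle Z[v]\rangle .
\end{equation*}

\begin{prop}
For $\omega\ge1/2$ and large $L$,
\begin{equation*}
K=\kappa e^{-i\omega L}\Big(\frac{\tilde\alpha(i\omega)^2}{\tilde\alpha(i)^2}\,\Pi+E(\omega)\Big),\qquad \|E\|+\|\partial_\omega E\|\le\frac CL ,
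\end{equation*}
where $C$ is independent of $L$ and $\omega$.
\end{prop}

\begin{proof}
Let a hat denote the Fourier transform in $x_2$. Upstream of the support of $g$,
\begin{equation*}
\big(\cR_0(ge_1)\big)_2^{\wedge}=\frac{i\xi}{2}\,\frac{e^{|\xi|x_1}}{s+|\xi|}\int e^{-|\xi|t}\hat g(t,\xi)\dd t .
\end{equation*}
We insert $F[z]$ and integrate by parts in $t$. Since $\tilde\alpha$ is even, we obtain
\begin{equation*}
\widehat{Kz}=\frac{\kappa\beta}{4}e^{-sL}\,i\xi\,M(|\xi|)e^{-L|\xi|}\,\widehat{x_2\chi^2z},\qquad M(\xi)=\frac{\xi-s}{\xi+s}\,\tilde\alpha(s+\xi)^2 .
\end{equation*}
The function $M(\xi)+\tilde\alpha(s)^2$ and its $\omega$-derivative are $O(\xi e^{2\xi})$. Hence, for $|t|\le2$, the convolution kernel of $i\xi M(|\xi|)e^{-L|\xi|}$ is
\begin{equation*}
-\frac1\pi\int_0^\infty\xi\sin(t\xi)M(\xi)e^{-L\xi}\dd\xi=\frac{2\tilde\alpha(s)^2}{\pi L^3}\,t+O(L^{-4}).
\end{equation*}
Since $x_2\chi^2z$ is even, its convolution with $t$ is $x_2\int t\chi^2z\dd t$. The choice of $\beta$ gives the assertion.
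\end{proof}

Let $D_0=\{(\kappa-1)^2+L^2(\omega-1)^2\le\varrho^2\}$. For large $L$ and $(\kappa,\omega)\in D_0$, the equation
\begin{equation*}
z=K(z-\Pi z)+Kx_2 \tag{3.5}
\end{equation*}
has a unique solution. Set $d_0=1-\langle z\rangle$. In the variables $\kappa$ and $\sigma=L(\omega-1)$, the function $d_0$ converges to $1-\kappa e^{-i\sigma}$ in $C^1$ as $L\to\infty$. We now fix $L$ so large that the following hold:
\begin{itemize}
\item $d_0$ has exactly one zero in $D_0$, and this zero is interior and non-degenerate;
\item $\|K(I-\Pi)\|<1$ on $D_0$;
\item $\|K\|<1$ at $(\kappa,k\omega)$ for all $(\kappa,\omega)\in D_0$ and $k\ge2$.
\end{itemize}
The last property uses (3.2). From now on, constants may depend on $L$.

\subsection{Convergence to the limit problem}

Let $S$ be a vertical strip of finite width which contains $Q$ and the support of $m_0(x_1)$. In this subsection, $\|\cdot\|$ is the norm of $L^2(S)$. We set $\cR=(i\omega+\partial_1-\nu\Delta)^{-1}\p$.

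\begin{prop}
Let $\omega$ range over a compact subset of $(0,\infty)$, and let $g\in L^2$ be supported in $S$.

\noindent
(i) For $j=0,1,2$, the field $v=\partial_\omega^j\cR g$ satisfies
\begin{equation*}
\|v\|+\|\partial_1v\|+\|\nabla v_2\|+\nu^{1/2}\|\nabla v\|\le C\|g\|. \tag{3.6}
\end{equation*}

\noindent
(ii) As $\e\to0$, the operators $\cR$ and their adjoints converge strongly on $L^2(S)$ to $\cR_0$ and its adjoint. For scalar $g$, the field $e^{\mp iy}\cR(e^{\pm iy}ge_1)$ converges to $(Tg)e_1$ in $L^2(S)$, together with its $x_1$-derivative. The convergence is uniform in $\omega$.
\end{prop}

\begin{proof}
For fixed $\xi_2$, the operator $\cR$ is the multiplier $\p(\xi)/\Lambda$ in $\xi_1$, where $\Lambda=i(\omega+\xi_1)+\nu|\xi|^2$. Let $\vartheta(\xi_1)$ be a cut-off function, supported away from the origin and equal to one near all values of $-\omega$. If $\nu\xi_2^2\ge1$, or on the support of $1-\vartheta$, we have $|\Lambda|\ge c(1+|\xi_1|+\nu|\xi|^2)$, and Plancherel's theorem applies.

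For $\nu\xi_2^2\le1$, the remaining kernel is a multiple of
\begin{equation*}
\int e^{ix_1\xi_1}\vartheta(\xi_1)\p(\xi)\Lambda^{-j-1}\dd\xi_1 .
\end{equation*}
The symbol $\vartheta\p$ is smooth in $\xi_1$, uniformly in $\xi_2$, and $|\partial_{\xi_1}\Lambda|\ge1$. After $j+1$ integrations by parts, $\Lambda^{-j-1}$ is replaced by the integrable function $\log\Lambda$. So the kernel and its $x_1$-derivative are bounded for bounded $x_1$. This proves (3.6), since $\partial_2v_2=-\partial_1v_1$.

By dominated convergence in both pieces, these one-dimensional operators, their adjoints and their $x_1$-derivatives converge strongly in the following two cases. If $\nu\to0$ with $\xi_2$ fixed, the limit is $T\p$. If $|\xi_2|\to\infty$ and $\nu\xi_2^2\to0$, the limit is $T\operatorname{diag}(1,0)$. Since $\nu\e^{-4}\to0$, dominated convergence in $\xi_2$ gives (ii).
\end{proof}

We set $\cB v=\mu v+V\cdot\nabla v+v\cdot\nabla V$, so that $\cR(i\omega+\cA)v=v+\cR\cB v$. We use the seminorms
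\begin{equation*}
N_1(v)=\e\big(\|v\|+\|\partial_1v\|+\nu^{1/2}\|\nabla v\|\big),\qquad N(v)=N_1(v)+\|v_2\|.
\end{equation*}
For $N(v)\le1$, we decompose $\cB v$ in two ways. First, (3.3), (3.4) and $\e^3\nu^{-1/2}=\e^{1/2}$ give
\begin{equation*}
-\e\cB v=(a\sin y+\kappa b\cos y)v_2e_1+O(\e^{1/2})\qquad\text{in }L^2. \tag{3.7}
\end{equation*}
Second, writing the convection terms in divergence form, we have
\begin{equation*}
\begin{gathered}
\cB v=\cB'v+\mu v_2e_2+\D H,\qquad \cB'v=\big(\mu v_1+2\partial_1(V_1v_1)\big)e_1,\\
\|\cB'v\|\le CN_1(v),\qquad \|\mu v_2\|+\|H\|\le C\e .
\end{gathered}
\tag{3.8}
\end{equation*}
Here the entries of $H$ are $0$, $V_1v_2+V_2v_1$ and $2V_2v_2$. Derivatives commute with $\cR$, so the bound for $\nabla v_2$ in (3.6) gives
\begin{equation*}
(\cR\cB v)_2=(\cR\cB'v)_2+O(\e)\qquad\text{in }L^2(S). \tag{3.9}
\end{equation*}
By (3.6)--(3.9), $N(\cR\cB v)\le CN(v)$. The same proof gives this bound for the derivatives of $\cR\cB$ in $(\kappa,\omega)$ up to order two.

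\begin{lem}
Let $\e\to0$ along a sequence, and let $(\kappa,\omega)$ converge, with a positive limit frequency. Suppose that $N(v^\e)\le1$ and
\begin{equation*}
v^\e+\cR\cB v^\e=\theta^\e\cR f+r^\e,\qquad \theta^\e\to\theta,\quad N(r^\e)\to0 .
\end{equation*}
Then a subsequence of $Z[v^\e]$ converges to a solution of $z=K(z+\theta x_2)$. If $z=0$ and $\theta=0$, then $N(v^\e)\to0$ along this subsequence.
\end{lem}

\begin{proof}
By (3.6), (3.8) and (3.9), $v_2^\e$ is the sum of a bounded sequence in $H^1(S)$ and a null sequence in $L^2(S)$. So a subsequence converges to some $v_2$, weakly in $L^2(S)$ and strongly in $L^2(Q)$. In particular, $Z[v^\e]$ converges to a limit $z$.

By (3.7) and Proposition 3.4, $w^\e=\e v_1^\e$ satisfies
\begin{equation*}
w^\e=T(av_2)\sin y+\kappa T(bv_2)\cos y+o(1)
\end{equation*}
in $L^2(S)$, together with its $x_1$-derivative. By (3.4),
\begin{equation*}
\cB'v^\e=\big(m_0w^\e+\e^{-1}(w^\e\partial_1V_1+2V_1\partial_1w^\e)\big)e_1+o(1).
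\end{equation*}
We average the oscillations using (3.3). The function $T(bv_2)$ vanishes on the support of $a$. On the support of $b$, we have $T(av_2)=e^{-sx_1}\chi z$. Therefore
\begin{equation*}
\cB'v^\e\rightharpoonup-\kappa\big(\tfrac12\partial_1b+b\,\partial_1\big)T(av_2)\,e_1=-F[z].
\end{equation*}
It follows from (3.9) that $v_2=(\cR_0F[z+\theta x_2])_2$. Hence $z=K(z+\theta x_2)$.

If $z=0$ and $\theta=0$, then $v_2=0$. By (3.6) and (3.7), $N_1(v^\e)\to0$. Then (3.8) and (3.9) give $\|v_2^\e\|\to0$.
\end{proof}

We now complete:

\begin{proof}[Proof of Theorem 3.1]
For small $\e$ and $(\kappa,\omega)\in D_0$, we claim that
\begin{equation*}
N(v)\le CN\big(v+\cR\cB v+\ell(v)\cR f\big). \tag{3.10}
\end{equation*}
Otherwise, we apply Lemma 3.5 to a sequence with $N(v^\e)=1$ and $\theta^\e=-\ell(v^\e)$. We obtain $z=K(z-\Pi z)$. Hence $z=0$ and $\theta=0$, which contradicts $N(v^\e)=1$.

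Thus the homogeneous problem for (2.5) has only the trivial solution, and (C2) holds on $D_0$ by the Fredholm alternative. Let $d_\e$ be the function in (C3). By (3.10), Lemma 3.5 and (3.5), $d_\e\to d_0$ uniformly. We differentiate the equation
\begin{equation*}
v+\cR\cB v+\ell(v)\cR f=\cR f
\end{equation*}
twice in $(\kappa,\omega)$ and apply (3.10). This shows that $d_\e$ is bounded in $C^2(D_0)$, so $d_\e\to d_0$ in $C^1$. Hence there exists $\e_1$ such that, for $\e<\e_1$, the function $d_\e$ has exactly one zero $(\kappa(\e),\omega(\e))$ in $D_0$. This zero is interior and non-degenerate. By Proposition 3.2 and the implicit function theorem, it is real analytic in $\e\in(0,\e_1)$.

We fix $k\ge2$. The operators $ik\omega(\e)+\cA_{\kappa(\e)}$ form a real analytic Fredholm family of index zero on $(0,\e_1)$. They are injective for small $\e$, depending on $k$. Indeed, Lemma 3.5 with $\theta^\e=0$ would otherwise give a non-zero solution of $z=Kz$ at the frequency $k\omega$, where $\|K\|<1$. By the analytic Fredholm theorem, they are invertible for all $\e\in(0,\e_1)$ outside a discrete set.

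We choose $\e$ outside the union of these countably many discrete sets, and so small that $\nu<\e_0$ and (3.1) hold. Let $D\subset D_0$ be a small disk centered at $(\kappa(\e),\omega(\e))$. Then (C2) and (C3) hold. For large $k$, (C1) follows from (2.4) for the coefficients $(e_1,\mu_0)$, since the other terms are of lower order. For the finitely many remaining $k$, it holds if $D$ is small. The proof is complete.
\end{proof}

\section{Flows with a decaying resistance}

In this section, we replace the infinite screen $\mu_0(x_1)$ by a resistance which decays at infinity.

\begin{thm}
There exist $\nu,\lambda>0$ and a family of solutions $(\Psi_\kappa,\mu_\kappa)$ of (2.2) satisfying (C1)--(C3), with the following properties.

\noindent
(i) $\Psi_\kappa\in C^9$ satisfies the assumptions of Proposition 2.1, and $\nabla^2\Psi_\kappa$ is bounded.

\noindent
(ii) $\mu_\kappa$ is continuous and positive, and $\mu_\kappa\in L^{12/11}\cap L^\infty$.

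\noindent
(iii) $V_\kappa=\nabla^\perp\Psi_\kappa-\lambda e_1$ belongs to $L^4\cap L^6$, and its second component belongs to $L^3$.

\noindent
(iv) $\Psi_\kappa$ and $\mu_\kappa$ depend on $\kappa$ continuously, and only inside $Q$.
\end{thm}

We first construct a flow with a wake for arbitrarily small viscosities.

\begin{prop}
For every sufficiently small viscosity $\iota>0$, there exists a smooth odd $\Psi$ such that $|\nabla\Psi-e_2|\le1/4$ and the following hold with constants independent of $\iota$.

\noindent
(a) All derivatives of $\nabla\Psi$ are bounded, and $|\Delta\Psi|+|G[\Psi]|\le C(1+|x_2|)^{-9/5}$.

\noindent
(b) On each compact subset of $\{x_2\ge0\}$, we have $G[\Psi]\ge cx_2$ for some $c>0$.

\noindent
Moreover, $\mu=m[\Psi,G[\Psi]]$ and $V=\nabla^\perp\Psi-e_1$ satisfy (ii) and (iii) of Theorem 4.1.
\end{prop}

\begin{proof}
We use the following functions of $x_1$:
\begin{gather*}
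l=\log(1+e^{x_1}),\qquad \tau=1+\iota l,\qquad \rho_0=(1+l)^{-3/2},\\
\rho=\rho_0+\frac\iota\tau,\qquad A=\exp\Big(-\int_{x_1}^\infty\rho_0\Big).
\end{gather*}
With a small constant $\gamma>0$, we prescribe $\Delta\Psi=\zeta$, where
\begin{equation*}
\zeta=\gamma A\zeta_0,\qquad \zeta_0(\tau,x_2)=x_2\tau^{-7/5}\Big(1+\frac{x_2^2}{124\tau}\Big)^{-31}.
\end{equation*}
For $x_2>0$ and $t=x_2^2/(124\tau+x_2^2)$, a computation gives
\begin{equation*}
(\partial_\tau-\partial_2^2)\zeta_0=\Big(\frac1{10}-\frac52t+32t^2\Big)\frac{\zeta_0}{\tau}\ge\frac{\zeta_0}{20\tau}.
\end{equation*}
We have $A'=\rho_0A$, $1-l'\le C\rho_0$ and $|\partial_1^2\zeta|\le C\rho\zeta$. Hence, for small $\iota$ and $x_2>0$,
\begin{equation*}
\frac{\rho\zeta}{30}\le\partial_1\zeta-\iota\Delta\zeta\le C\rho\zeta,\qquad |\partial_1\zeta|\le C\rho\zeta,\qquad |x_2\partial_2\zeta|\le C\zeta. \tag{4.1}
\end{equation*}

We set $w=\int_{x_2}^\infty\zeta\dd x_2$ and $V=-\p(we_1)=\nabla^\perp\phi$ with $\phi$ odd. Then $\Psi=x_2+\phi$ satisfies $\Delta\Psi=\zeta$. With
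\begin{equation*}
\bar w=A\tau^{-2/5}(1+x_2^2/\tau)^{-30},
\end{equation*}
we have $|w|+|x_2\zeta|\le C\gamma\bar w$ and $|\partial_1w|\le C\rho\bar w$. Direct integration shows that $\bar w\in L^4\cap L^6$ and $\rho\bar w\in L^{12/11}\cap L^\infty$. Since $V_2=\partial_2\Delta^{-1}\partial_1w$ and $\partial_1w\in L^{6/5}$, we obtain (iii).

We estimate $V$ by the Fourier transform in $x_2$. We have
\begin{equation*}
\hat\phi=-\frac{1}{2|\xi|}\int e^{-|\xi||x_1-r|}\hat\zeta(r,\xi)\dd r,\qquad
|\partial_1^j\hat\zeta|\le C_{j,n}\frac{\gamma A\rho^{\min(j,1)}\tau^{-2/5}\sqrt\tau|\xi|}{(1+\sqrt\tau|\xi|)^{n}}
\end{equation*}
for all $j$ and $n$. Consequently, for $i\ge1$,
\begin{equation*}
|\partial_1^j\partial_2^i\phi(x)|\le C\gamma\int A(r)\rho(r)^{\min(j,1)}P(r)\dd r,\qquad P(r)=\frac{\sqrt{\tau(r)}}{\tau(r)+|x_1-r|^2}. \tag{4.2}
\end{equation*}
For $j\ge1$, we also have $|\partial_1^j\phi|\le C\gamma\int A\rho\tau^{-2/5}\dd r\le C\gamma$. Since $|\tau'|\le1$, the integral of $P$ is bounded. So $V$ and each of its derivatives are $O(\gamma)$.

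We claim that the integral in (4.2) is at most $C\rho(x_1)$ for $j=1$. This is clear for $x_1\le1$. For $x_1\ge1$, we have $\rho(r)\le C\rho(x_1)$ when $r\ge x_1/2$. The remaining part is bounded by
\begin{equation*}
Cx_1^{-2}\int_{-\infty}^{x_1}A\rho\sqrt\tau\dd r\le Cx_1^{-3/2}\le C\rho(x_1).
\end{equation*}
Thus $|V_2|\le C\gamma\rho|x_2|$. By (4.1), $|V\cdot\nabla\zeta|\le C\gamma\rho|\zeta|$. For small $\gamma$, we conclude that
\begin{equation*}
\rho\zeta/40\le G[\Psi]\le C\rho\zeta\qquad\text{for }x_2>0 .
\end{equation*}
This gives (a) and (b). By Proposition 2.1, $\mu$ is bounded, continuous and positive.

It remains to show that $\mu\in L^q$ for $q=12/11$. Let $g\in C_c^\infty$ be odd with $0\le g\le G[\Psi]$ for $x_2>0$, and let $m=m[\Psi,g]$. Multiplying the equation of $m$ by $\Psi m^{q-1}$ gives
\begin{equation*}
\frac1q\int m^q|\nabla\Psi|^2=\int\Psi g\,m^{q-1}+\Big(1-\frac1q\Big)\int\Psi\zeta\,m^q .
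\end{equation*}
Since $|\Psi\zeta|\le C\gamma$, we obtain $\|m\|_q\le C\|\rho\bar w\|_q$ for small $\gamma$. We let $g$ increase to $G[\Psi]$ in the upper half plane.
\end{proof}

We next insert a thin screen in this flow and magnify it.

\begin{prop}
There exists $\e_0>0$ with the following property. Let $0<\nu<\e_0$, and let $\mu_0\in C_c^\infty$ be non-negative and satisfy (3.1). Then, for a sequence $h\to0$, there exist smooth odd $\Psi^h$ such that $\Psi^h$ and $\mu^h=m[\Psi^h,G[\Psi^h]]$ satisfy (i)--(iii) of Theorem 4.1 for some $\lambda=\lambda_h$, and
\begin{gather*}
\partial_2\Psi^h\ge c,\qquad |\nabla\Psi^h|\le C,\qquad |\nabla^2\Psi^h|\le Ch,\\
\Psi^h\to x_2\ \text{ in }C^4_{\mathrm{loc}},\qquad \mu^h\to\mu_0(x_1)\ \text{ locally uniformly}.
\end{gather*}
\end{prop}

\begin{proof}
We divide the stream function of Proposition 4.2 by its speed at the origin. This gives $\Psi^o$ with $\nabla\Psi^o(0)=e_2$, for a sequence of viscosities which we write as $\nu h$ with $h\to0$. Until the last step, $G$ refers to the viscosity $\nu h$.

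Let $x_1=X(x_2)$ be the gradient line of $\Psi^o$ through the origin. We use the coordinates $\varphi=x_1-X(x_2)$ and $x_2$, and set $t=\varphi/h$. On $\{\varphi=0\}$ we have $\nabla\Psi^o\cdot\nabla\varphi=0$. We define functions of $x_2$ by evaluating on this line:
\begin{equation*}
\gamma_1=|\nabla\varphi|^2,\qquad \gamma_2=\nabla^\perp\Psi^o\cdot\nabla\varphi=\gamma_1\partial_2\Psi^o,\qquad \gamma_3=\partial_\varphi(\nabla\Psi^o\cdot\nabla\varphi).
\end{equation*}
We set
\begin{equation*}
\mu^s=h^{-1}\chi_0(x_2)\mu_0(t),\qquad \Psi=\Psi^o+\theta,\qquad \theta=h^2\chi_0(\varphi)\Theta(t,x_2).
\end{equation*}
Here $\Theta$ vanishes at $t=-\infty$ with its derivatives and solves
\begin{equation*}
\begin{gathered}
\gamma_1\big(\gamma_2\partial_t^3\Theta-\nu\gamma_1\partial_t^4\Theta+\chi_0\partial_t(\mu_0\partial_t\Theta)\big)=-P,\\
P=(\chi_0'\partial_2\Psi^o+\chi_0\Delta\Psi^o)\mu_0+\chi_0\gamma_3t\mu_0' ,
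\end{gathered}
\tag{4.3}
\end{equation*}
where $\chi_0=\chi_0(x_2)$ and the derivatives of $\Psi^o$ are taken at $\varphi=0$.

The operator $(\gamma_2-\nu\gamma_1\partial_t)^{-1}$ is bounded on functions which are $O(e^{-|t|/2})$, uniformly for small $\nu$. So are its $x_2$-derivatives. By (3.1), we can solve (4.3) for $\partial_t^3\Theta$ by a Neumann series. The solution is smooth, odd in $x_2$ and supported in $|x_2|<2$. For $j\le4$ it satisfies
\begin{equation*}
|\partial_2^j\partial_t^i\Theta|\le C\e_0(1+|t|)^{2-i}\quad(i\le2),\qquad |\partial_2^j\partial_t^i\Theta|\le C\e_0e^{-|t|/2}\quad(i=3,4).
\end{equation*}
In particular, $\|\theta\|_{C^2}\le C\e_0$.

We expand in $h$. Freezing a coefficient at $\varphi=0$ produces a factor $ht$, which is absorbed by the exponential decay. We obtain
\begin{align*}
G[\Psi]-G[\Psi^o]&=h^{-1}\gamma_1\big(\gamma_2\partial_t^3\Theta-\nu\gamma_1\partial_t^4\Theta\big)+O(\e_0),\\
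\D(\mu^s\nabla\Psi)&=h^{-1}\big(P+\gamma_1\chi_0\partial_t(\mu_0\partial_t\Theta)\big)+O(\e_0).
\end{align*}
By (4.3), the sum $r$ of the left-hand sides is $O(\e_0)$. It is supported in a fixed compact set. By Proposition 2.1,
\begin{equation*}
\mu:=m[\Psi,G[\Psi]]=\mu^s+m[\Psi,G[\Psi^o]]+m[\Psi,r].
\end{equation*}
The last term is $O(\e_0)$ and is supported in a fixed compact set. The second term is bounded and positive, and on this set it is bounded below by a constant, by (b) and (2.3). Hence $\mu>0$ for small $\e_0$. Outside a compact set, $\mu$ agrees with $m[\Psi^o,G[\Psi^o]]$.

Finally, $\Psi^h(x)=h^{-1}\Psi(hx)$ and $\mu^h(x)=h\mu(hx)$ solve (2.2) with the viscosity $\nu$. They have the stated properties by the above bounds.
\end{proof}

\begin{proof}[Proof of Theorem 4.1]
We apply Theorem 3.1 with $\e_0$ from Proposition 4.3, and set
\begin{equation*}
\Psi^h_\kappa=\Psi^h+\phi_\kappa,\qquad \mu^h_\kappa=m[\Psi^h_\kappa,G[\Psi^h_\kappa]].
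\end{equation*}
For small $h$, the gradient lines of $\Psi^h$ are almost vertical near $Q$, so $\mu^h_\kappa=\mu^h$ outside $Q$. Inside $Q$, the function $\mu^h_\kappa$ is obtained by integrating along gradient lines from the line $x_2=2$. Hence it converges uniformly to the coefficient in Theorem 3.1, which is positive on $Q$. Thus (i)--(iv) hold for small $h$.

Let $\cA^h_\kappa$ be the linearized operator. Suppose that
\begin{equation*}
(ik\omega+\cA^h_\kappa)v=\theta\,\p f,\qquad k\ge1,\quad(\kappa,\omega)\in D,\quad\theta\in\mathbb C.
\end{equation*}
Proposition 2.2 applies to $(\nabla^\perp\Psi^h,\mu^h)$ for small $h$, and the remaining coefficients are bounded and supported in $Q$. Therefore
\begin{equation*}
\|\nabla v\|_2^2+k\|v\|_2^2\le C\big(\|v\|_{L^2(Q)}^2+|\theta|^2\big). \tag{4.4}
\end{equation*}

Suppose that (C1) fails along a sequence $h\to0$. We normalize the solutions by $\|v\|_{L^2(Q)}=1$. By (4.4), $k$ is bounded, and a subsequence converges weakly in $H^1$ and strongly in $L^2(Q)$. The limit contradicts (C1) in Theorem 3.1. In the same way, the homogeneous problem for (2.5) has only the trivial solution for small $h$, so (C2) holds by the Fredholm alternative. The same compactness shows that the solutions of (2.5) are bounded, and that $d$ converges uniformly on $D$ to the function in Theorem 3.1. Hence (C3) holds for small $h$. The proof is complete.
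\end{proof}

\section{Approximation by small disks}

In this section, we show that the linear time-periodic problem outside many small disks converges in norm to the Brinkman problem (Theorem 5.2). We fix $\nu$ and $\lambda$ from Theorem 4.1 and let $\omega$ range over a compact subset of $(0,\infty)$. For $k\in\mathbb Z$ we set
\begin{equation*}
\cO_k=(ik\omega+\lambda\partial_1-\nu\Delta)^{-1}\p,\qquad \|v\|_X=\|v\|_4+\|v\|_6+\|v_2\|_3 .
\end{equation*}
We recall from \cite[Theorem VII.4.1]{Ga} that, for $1<q<3/2$, the field $v=\cO_0g$ satisfies
\begin{equation*}
\|v\|_{3q/(3-2q)}+\|v_2\|_{2q/(2-q)}+\|\nabla v\|_{3q/(3-q)}\le C\|g\|_q. \tag{5.1}
\end{equation*}

\begin{prop}
Let $v=\cO_k(g+\D H)$. Then
\begin{equation*}
(1+|k|)^{1/6}\|v\|_X+\|\nabla v\|_2\le C\big(\|g\|_{12/11}+\|g\|_2+\|H\|_2+\|H_{12}\|_{12/7}+\|H_{21}\|_{12/7}\big),
\end{equation*}
and $v\in H^1$ if $k\ne0$. Moreover, $\cO_k$ maps bounded subsets of $H^{-1}$ with a fixed compact support to relatively compact sets for $\|\cdot\|_X$.
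\end{prop}

\begin{proof}
For $k\ne0$, the estimate follows from (2.4) and interpolation. Let $k=0$. For $g$ we use (5.1) with $q=12/11$ and $q=6/5$. For $H$, Plancherel's theorem bounds $\nabla v$ and $v_2$ in $L^2$. Modulo a gradient, the diagonal part of $\D H$ is $\partial_1(H_{11}-H_{22})e_1$, and its contribution is bounded in $H^1$. The contribution of the off-diagonal part is bounded in $L^4$, by duality with (5.1) for $q=4/3$. The $L^6$-bound follows by interpolation.

For the last assertion, let $J$ be a mollifier. It maps the given set to a relatively compact set of data $g$. As $J$ tends to the identity, $\|v-Jv\|_X\to0$ uniformly, since $\nabla v$ is bounded in $L^2$.
\end{proof}

Let $X$ be the closure for $\|\cdot\|_X$ of the fields $\cO_0g$ with symmetric $g\in C_c^\infty$. It contains all symmetric solenoidal $H^1$-fields. Let $Y$ be the space of tensors $H$ which have the parities of $v\otimes v$, with the norm
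\begin{equation*}
\|H\|_Y=\|H\|_2+\|H\|_3+\|H_{12}\|_{12/7}+\|H_{21}\|_{12/7}.
\end{equation*}
Let $\mathcal X$ be the space of real series $v=\sum_kv^ke^{ik\omega t}$ with $\sum_k\|v^k\|_X<\infty$, regarded as sequences. We define $\mathcal Y$ from $Y$ in the same way. By H\"older's inequality, the tensor product is bounded from $\mathcal X\times\mathcal X$ to $\mathcal Y$. We write $\cO$ for the operator which acts as $\cO_k$ on the $k$-th coefficient, and $u=\lambda e_1+v$.

Let $\Box=(-R,R)^2$, and let $\mu$ range over a compact set of even, positive, continuous functions on $\overline\Box$. We divide $\Box$ into squares of side $\delta=R/n$ with centers $x_j$, and set
\begin{equation*}
\sigma_j=\frac{\mu(x_j)\delta^2}{4\pi\nu},\qquad r_j=\delta e^{-1/\sigma_j},\qquad \mathcal D^n=\bigcup_j\overline{B(x_j,r_j)} .
\end{equation*}
Let $W$ be the space of all solenoidal fields in $H^1(\Box)$, and $W^n$ the subspace of those vanishing on $\mathcal D^n$. An element $g\in W^*$ extends to a distribution in $H^{-1}$ supported in $\overline\Box$. Two extensions differ by a gradient, so $\cO_kg$ is well defined.

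For $H\in\mathcal Y$, we consider
\begin{equation*}
v^k=\cO_k(g^k-\D H^k),\qquad k\in\mathbb Z, \tag{5.2}
\end{equation*}
with one of the following two conditions.
\begin{itemize}
\item $u^k\in W^n$, and $g^k\in W^*$ annihilates $W^n$. This is the non-slip problem outside $\mathcal D^n$. We write $v=\cG^n(H)$.
\item $g^k=-\mu1_\Box u^k$. We write $v=\cG(H)$.
\end{itemize}

\begin{thm}
For large $n$, $\cG^n$ and $\cG$ are well-defined bounded affine maps from $\mathcal Y$ to $\mathcal X$, and $I+\cO\mu1_\Box$ is invertible on $\mathcal X$. The map $\cG^n$ is continuous in $(\mu,\omega)$ in norm, and $\cG^n\to\cG$ in norm, uniformly in $(\mu,\omega)$.
\end{thm}

\begin{proof}
For $g\in W^*$ and $w=\cO_kg$, Plancherel's theorem and (2.4) give
\begin{equation*}
\operatorname{Re}\langle g,\bar w\rangle=\nu\|\nabla w\|_2^2,\qquad |\langle g,\bar w\rangle|\ge c\big(\|\nabla w\|_2^2+|k|\|w\|_2^2\big),
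\end{equation*}
where the last term is absent for $k=0$. Each element of $W$ extends boundedly to a compactly supported solenoidal field, by extending its stream function. So the equation of $w$ gives $|\langle g,\bar w\rangle|\ge c_k\|g\|_{W^*}^2$.

The Lax--Milgram theorem on the annihilator of $W^n$ now gives a unique solution of the first problem. For fixed $k$, the force $g^k$ is bounded in $W^*$ uniformly in $n$. For the second problem, the first identity shows that $I+\cO_k\mu1_\Box$ is injective, and we apply the Fredholm alternative. By uniqueness, the solutions are real and symmetric. For $k\ne0$, testing with $\bar v^k$ gives
\begin{equation*}
\|v^k\|_X\le C|k|^{-1/6}\|H^k\|_2
\end{equation*}
in both problems. Hence it suffices to prove convergence and continuity for a fixed $k$, which we now omit from the notation.

Let $n\to\infty$, let $(\mu,\omega)$ converge, and let $H_n\rightharpoonup H$ in $Y$. Along a subsequence, the solutions of the first problem satisfy $g_n\rightharpoonup g$ in $W^*$ and $u_n\rightharpoonup u$ in $W$. We shall show that
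\begin{equation*}
g=-\mu u\qquad\text{in }W^*. \tag{5.3}
\end{equation*}
By uniqueness, the forces of the second problem with the data $H_n$ then have the same weak limit. By the compactness in Proposition 5.1, the difference of the two solutions tends to zero in $X$. This gives the uniform convergence.

We prove (5.3) by oscillating test functions, following \cite{CM}, \cite{Al}. Let $\varphi=\nabla^\perp\psi$ be smooth, and let $l_j(x)=\nabla\psi(x_j)\cdot(x-x_j)$. We fix a smooth function $\Gamma$ on $(0,\infty)$ with $\Gamma(t)=\log(1/t)$ for $t\le1/4$ and $\Gamma(t)=0$ for $t\ge1/2$. With $r=|x-x_j|$, we set
\begin{gather*}
E_j=\nabla^\perp\big(l_j\Gamma(r/\delta)\big),\qquad \psi_j=\chi_0(r/r_j)\big(\sigma_jl_j\log(r/r_j)+\psi-\psi(x_j)-l_j\big),\\
\varphi_n=\varphi-\sum_j\big(\sigma_jE_j+\nabla^\perp\psi_j\big).
\end{gather*}
Since $\sigma_j\log(\delta/r_j)=1$, we have $\varphi_n\in W^n$. In the $j$-th square,
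\begin{equation*}
|\nabla(\varphi_n-\varphi)|\le C\delta^2/r+C1_{\{r<2r_j\}} .
\end{equation*}
Hence $\varphi_n-\varphi\to0$ in $W^{1,3/2}_0(\Box)$. Outside the $j$-th disk, the $L^2$-norm of $\nabla^2\psi_j$ is $O(\delta^2)$.

Near $x_j$, the field $E_j$ differs by a constant from the Stokes flow of the point force $4\pi\varphi(x_j)$. After cutting off the pressure of this flow, we have
\begin{equation*}
-\Delta E_j+\nabla q_j=-\Sigma_j\quad\text{for }x\ne x_j,\qquad \int\Sigma_j=4\pi\varphi(x_j),\qquad |\Sigma_j|\le C\delta^{-2},
\end{equation*}
with $q_j$ and $\Sigma_j$ supported in the $j$-th square. Let $\bar u_j$ be the mean of $u_n$ over this square. Since $u_n$ is solenoidal and vanishes on the disks, Poincar\'e's inequality gives
\begin{equation*}
\nu\int\nabla u_n:\nabla(\varphi_n-\varphi)=\sum_j\mu(x_j)\delta^2\,\bar u_j\cdot\varphi(x_j)+O(\delta)\|\nabla u_n\|_{L^2(\Box)}\to\int_\Box\mu u\cdot\varphi .
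\end{equation*}
We test (5.2) with $\varphi_n-\varphi$. Since $H_n$ is bounded in $L^3$, all other terms tend to zero. So $\langle g_n,\varphi_n-\varphi\rangle\to\int_\Box\mu u\cdot\varphi$. Since $\langle g_n,\varphi_n\rangle=0$, we obtain (5.3).

Continuity for fixed $n$ follows from the same compactness argument. In this case the radii converge to positive limits. Each test field for the limit disks is a strong limit of test fields for the varying disks, obtained by composing its stream function with diffeomorphisms close to the identity. The proof is complete.
\end{proof}

\section{Time-periodic solutions}

We now construct the periodic solution. We write the periodic problem for (2.1) as
\begin{equation*}
\cF_\mu(v):=v+\cO\big(\D(v\otimes v)+\mu(\lambda e_1+v)\big)=0,\qquad v\in\mathcal X.
\end{equation*}
Let $U_\kappa=\lambda e_1+V_\kappa$ and $\mu_\kappa$ be given by Theorem 4.1. The field $V_\kappa+\cO_0(\D(V_\kappa\otimes V_\kappa)+\mu_\kappa U_\kappa)$ solves the homogeneous Oseen system and lies in $L^4$, so it vanishes. Thus $V_\kappa\in X$ and $\cF_{\mu_\kappa}(V_\kappa)=0$.

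The derivative of $\cF_{\mu_\kappa}$ at $V_\kappa$ acts on the $k$-th coefficient as
\begin{equation*}
\mathcal L_kv=v+\cO_k\big(\D(V_\kappa\otimes v+v\otimes V_\kappa)+\mu_\kappa v\big).
\end{equation*}
Approximating $V_\kappa$ and $\mu_\kappa$ by compactly supported functions, we see from Proposition 5.1 that $\mathcal L_k-I$ is compact on $X$. Its norm tends to zero as $|k|\to\infty$. For $k\ne0$, its range consists of $H^1$-fields. By (C1) and (C2), the operators $\mathcal L_k$ for $|k|\ge2$ and $\mathcal L_1+\ell(\cdot)\cO_1f$ are therefore invertible, uniformly in $k$ and on $D$. For $k=0$, we vary the resistance.

\begin{prop}
There exist even functions $m_1,\dots,m_J\in C_c(\R^2)$ and bounded linear maps $\Lambda_\kappa:X\times\R^J\to\R^J$, continuous in $\kappa$, such that
\begin{equation*}
(v,c)\mapsto\big(\mathcal L_0v+\mathcal J_\kappa c,\ \Lambda_\kappa(v,c)\big),\qquad \mathcal J_\kappa c=\sum_jc_j\cO_0(m_jU_\kappa),
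\end{equation*}
is invertible on $X\times\R^J$ for all $(\kappa,\omega)\in D$.
\end{prop}

\begin{proof}
Let $g\in C_c^\infty$ be symmetric. By Proposition 2.1, there is an even $m\in C_c$ such that $mU_\kappa$ and $g$ have the same rotation. Then $\cO_0(mU_\kappa)=\cO_0g$. So the fields $\cO_0(mU_\kappa)$ are dense in $X$.

The range of $\mathcal L_0$ is closed and of finite codimension, and $\kappa$ ranges over a compact interval. Hence finitely many $m_j$ make $(v,c)\mapsto\mathcal L_0v+\mathcal J_\kappa c$ surjective for all $\kappa$. The kernels have dimension $J$ and form a vector bundle over the interval, so they have a continuous basis. Dual functionals, chosen locally and patched by a partition of unity, define $\Lambda_\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
Let $\eta>0$ be small. For $c\in\R^J$ with $|c|\le\eta$, the function $\mu=\mu_\kappa+\sum_jc_jm_j$ is positive.

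We first replace $\cF_\mu$ by a map whose zeros are non-slip solutions. As $R\to\infty$, the map $\cF_{\mu1_\Box}$ converges to $\cF_\mu$, by Proposition 5.1 and Theorem 4.1 (ii). By the definition of $\cG$,
\begin{equation*}
\cF_{\mu1_\Box}(v)=(I+\cO\mu1_\Box)\big(v-\cG(v\otimes v)\big).
\end{equation*}
We set
\begin{equation*}
\cF^n(v)=(I+\cO\mu1_\Box)\big(v-\cG^n(v\otimes v)\big).
\end{equation*}
We take $R$ large and then $n$ large. By Theorem 5.2, $\cF^n-\cF_\mu$ and its Lipschitz constant in $v$ are at most $\eta^2$ on the ball $\|v-V_\kappa\|_{\mathcal X}\le1$, uniformly in $(\kappa,\omega,c)$. Moreover, $\cF^n$ is continuous in these parameters.

For given $(\kappa,\omega,c)$, we look for $v\in\mathcal X$, $q_0\in\R^J$ and $q_1\in\mathbb C$ such that
\begin{equation*}
\begin{gathered}
\cF^n(v)+\mathcal J_\kappa q_0+2\operatorname{Re}\big(q_1e^{i\omega t}\cO_1f\big)=0,\\
\Lambda_\kappa(v^0-V_\kappa,\,c+q_0)=0,\qquad \ell(v^1)-q_1=\eta .
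\end{gathered}
\tag{6.1}
\end{equation*}
The linear part of this system in $(v-V_\kappa,c+q_0,q_1)$ is
\begin{gather*}
\mathcal L_0(v^0-V_\kappa)+\mathcal J_\kappa(c+q_0)=0,\qquad \Lambda_\kappa(v^0-V_\kappa,c+q_0)=0,\\
\mathcal L_1v^1+q_1\cO_1f=0,\qquad \ell(v^1)-q_1=\eta,\qquad \mathcal L_kv^k=0\quad(k\ge2).
\end{gather*}
It is uniformly invertible. In its solution, $q_0=-c$, and $v^1$ is $\eta$ times the solution of (2.5), so that $q_1=-\eta d$. For $\|v-V_\kappa\|_{\mathcal X}=O(\eta)$, the remainder is $O(\eta^2)$ and its Lipschitz constant is $O(\eta)$. By the contraction principle, (6.1) has a solution which is continuous in $(\kappa,\omega,c)$ and satisfies
\begin{equation*}
q_0=-c+O(\eta^2),\qquad q_1=-\eta\,d(\kappa,\omega)+O(\eta^2).
\end{equation*}

On the boundary of $D\times\{|c|\le\eta\}$, the map $(q_1,q_0)$ is homotopic to $(-\eta d,-c)$ through non-vanishing maps, provided $\eta$ is small. By (C3), its Brouwer degree is not zero. Hence $q_0=0$ and $q_1=0$ for some $(\kappa,\omega,c)$. For these parameters,
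\begin{equation*}
v=\cG^n(v\otimes v),\qquad \ell(v^1)=\eta\ne0 .
\end{equation*}
Thus $u=\lambda e_1+v$ is a non-stationary $2\pi/\omega$-periodic weak solution of the Navier-Stokes equations with viscosity $\nu$ in $\R^2\setminus\mathcal D^n$. It vanishes on the disks.

It remains to check the regularity. By Proposition 5.1 and the proof of Theorem 5.2, $\sum_k\|\nabla v^k\|_2<\infty$. So the Fourier coefficients of $u\cdot\nabla u$ are summable in $L^2+L^{3/2}$. We use local regularity for the stationary Stokes system for $k=0$, and the $L^q$-resolvent estimates in an exterior domain \cite{FaS} for $k\neq0$. They show that the $v^k$ are summable in a H\"older space. Then $u\cdot\nabla u$ is continuous in $L^2$, so $u$ is a strong solution, and it is smooth by the standard regularity theory. Since $v\in C(\R;L^4)$ is periodic and uniformly H\"older continuous in $x$, it tends to zero as $|x|\to\infty$, uniformly in $t$.

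Finally, with $\rho=\nu|u_\infty|/\lambda$, the field $\rho\nu^{-1}u(\rho x,\rho^2t/\nu)$ solves (1.1) after a rotation. The constant $\rho$ does not depend on $n$, and the area of $\mathcal D^n$ tends to zero as $n\to\infty$. The proof is now complete.
\end{proof}

\begin{proof}[Proof of Corollary 1.2]
Let $u_0=u(\cdot,0)$, and let $\tilde u$ be the mild solution of \cite{Ab} for these data. By \cite[Theorem 4.5 and Proposition 6.2]{Ab}, $\tilde u-u_0$ is locally bounded in time with values in $H^1_0$. So is $u-u_0$, since the coefficients $v^k$ for $k\ne0$ are summable in $H^1$. Both solutions are bounded on bounded time intervals. Hence $w=\tilde u-u$ satisfies
\begin{equation*}
\frac{\mathrm d}{\mathrm dt}\|w\|_2^2\le\frac12\|u\|_\infty^2\|w\|_2^2,\qquad w(0)=0 .
\end{equation*}
Thus $\tilde u=u$ is periodic and non-constant in time, and it has no limit.
\end{proof}

\end{document}
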